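\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\GG{\mathcal{G}}
\def\OO{\mathcal{O}}
\def\MM{\mathcal{M}}
\def\ep{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}

\title{Littlewood--Richardson Coefficients for\\ Factorial Grothendieck Polynomials}
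\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a complete Littlewood--Richardson rule for factorial Grothendieck polynomials, with one factor of skew shape and with independent second alphabets. This answers a question of McNamara. We then show that the positivity visible in the rule holds for all products of double Grothendieck polynomials, as conjectured by Gao and Xiong, and for their quantum analogues, as conjectured by Samuel. The same method proves the positivity conjecture for the equivariant quantum $K$-theory of $G/P$.
\end{abstract}

\section{Introduction}

Fix a positive integer $n$ and a parameter $\beta$, and put
\[
y\oplus z=y+z+\beta yz,\qquad y\ominus z=\frac{y-z}{1+\beta z}.
\]
A \emph{set-valued tableau} $T$ of skew shape $\theta$ assigns a non-empty subset $T(\alpha)$ of $[n]=\{1,\dots,n\}$ to each cell $\alpha$, so that every choice of one number from each cell is a semistandard tableau. An \emph{entry} of $T$ is a pair $(r,\alpha)$ with $r\in T(\alpha)$, and $|T|$ is the number of entries. The content $c(\alpha)$ of a cell is its column number minus its row number. For $x=(x_1,\dots,x_n)$ and $b=(b_i)_{i\in\Z}$, McNamara \cite{Mc} introduced the factorial Grothendieck polynomial
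\[
G_\theta(x|b)=\sum_T\beta^{|T|-|\theta|}\prod_{(r,\alpha)}\bigl(x_r\oplus b_{r+c(\alpha)}\bigr),
\]
the product being over the entries of $T$. He proved that it is symmetric in $x$ and that the polynomials indexed by partitions with at most $n$ parts form a basis of the symmetric polynomials. Given a second sequence $a$, one may therefore write
\begin{equation}\label{defg}
G_\theta(x|b)\,G_\mu(x|a)=\sum_\nu g_{\theta\mu}^\nu(a,b)\,G_\nu(x|a).
\end{equation}

The main theorem of \cite{Mc} is a rule for $g_{\theta\mu}^\nu(0,0)$, extending that of Buch \cite{Bu}. It comes from a formula proved there in two cases: when $\theta$ has at most one box in each column, and when $b$ and certain of the $a_j$ vanish. McNamara showed that this formula fails in general and left the complete rule open. We find that it has a simple repair.

Put bars on some of the entries of $T$. Read the entries in \emph{column order}: the columns from right to left, each column downwards, and each cell from largest to smallest. Starting from $\mu$, add a box to row $r$ whenever a barred $r$ is read. The barred tableau \emph{fits} $(\mu,\nu)$ if every diagram so obtained is a partition and the last is $\nu$. If $\rho$ is the partition present just before $(r,\alpha)$ is read, set
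\[
z(r,\alpha)=b_{r+c(\alpha)}\ominus a_{\rho_r+n+1-r}.
\]
Call a barred entry $(r,\alpha)$ \emph{stacked} if the cell directly below $\alpha$ contains a barred $r+1$, and the boxes added by these two entries lie in the same column.

\begin{thmA}
For every skew diagram $\theta$ and all partitions $\mu,\nu$ with at most $n$ parts,
\[
g_{\theta\mu}^\nu(a,b)=\sum_T\beta^{|T|-|\theta|}
\prod_{(r,\alpha)\ \mathrm{unbarred}}z(r,\alpha)
\prod_{\substack{(r,\alpha)\ \mathrm{barred}\\ \mathrm{not\ stacked}}}\bigl(1+\beta z(r,\alpha)\bigr),
\]
where $T$ runs over the barred set-valued tableaux of shape $\theta$ which fit $(\mu,\nu)$.
\end{thmA}

McNamara's formula is the one in which stacked entries also contribute a factor. We deduce Theorem A from Theorem \ref{hecke}, a rule in which $\theta$ is replaced by an arbitrary permutation.

For $\beta=0$, Theorem A is the rule of Molev and Sagan \cite{MS}. When $\theta$ is a partition, rules of other forms are known. Those of Pechenik and Yong \cite{PY} and of Wheeler and Zinn-Justin \cite{WZ} cover $b=a$, and the pipe puzzles of Fan, Guo and Xiong \cite{FGX} cover independent $a$ and $b$. We know of no earlier rule for skew $\theta$. The exception for stacked entries is reminiscent of the restriction on starred labels in a conjecture of Thomas and Yong \cite{TY}, proved in \cite{PY}.

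Each term of our rule is a positive combination of squarefree monomials in the quantities $b_i\ominus a_j$. Our second result is that this holds for all permutations. Let $\GG_w(x;a)$ be the double Grothendieck polynomial of $w\in S_\infty$, normalised by $\GG_{w_0}(x;a)=\prod_{i+j\le m}(x_i\oplus a_j)$ for the longest element $w_0$ of $S_m$. Write
\begin{equation}\label{defc}
\GG_u(x;b)\,\GG_v(x;a)=\sum_w c_{uv}^w(a,b)\,\GG_w(x;a).
\end{equation}

\begin{thmB}
Let $u,v,w\in S_\infty$ and $\Delta=\ell(u)+\ell(v)-\ell(w)$. There are non-negative integers $n_S$, indexed by finite sets $S$ of pairs of positive integers with $|S|\ge\Delta$ and almost all zero, such that
\[
c_{uv}^w(a,b)=\sum_S n_S\,\beta^{|S|-\Delta}\prod_{(i,j)\in S}(b_i\ominus a_j).
\]
\end{thmB}

Without the assertion that the monomials are squarefree, this was conjectured by Gao and Xiong \cite[Conjecture 2.12]{GX}, who proved the case $\beta=0$. It was known for separated descents \cite{FGX} and, by recent work of Samuel \cite{Sa}, for Pieri products. Samuel also conjectured a quantum version, which follows from Theorem \ref{triple} below. The proof adapts to give the following statement, whose notation is recalled in Section \ref{flags}.

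\begin{thmC}
Let $N_{uv}^{w,d}$ be a Schubert structure constant of the equivariant quantum $K$-theory of a flag variety $G/P$. Then $(-1)^{\ell(u)+\ell(v)-\ell(w)-\deg d}N_{uv}^{w,d}$ is a polynomial with non-negative integer coefficients in the elements $e^{-\alpha_i}-1$, where the $\alpha_i$ are the simple roots.
\end{thmC}

This is a conjecture of Buch, Chaput, Mihalcea and Perrin \cite{BCMP1}, which extends earlier conjectures in \cite{LM,BM}. For $d=0$ it is the theorem of Anderson, Griffeth and Miller \cite{AGM}. The non-equivariant case for minuscule varieties and quadrics is proved in \cite{BCMP2}.

Sections 2 to 4 are elementary and contain the proof of Theorem A. The last two sections are geometric and independent of these. They follow Brion \cite{Br} and \cite{AGM} in combining Bott--Samelson resolutions with a vanishing theorem, and they follow \cite{GX} in taking the $b_i\ominus a_j$ from the weights of a space of matrices. To this we add a degeneration argument for Hodge modules and, in the quantum case, a divisor coming from the space of quasimaps. We do not obtain a combinatorial rule for the $n_S$ in general. Such a rule would include a Littlewood--Richardson rule for Schubert polynomials.

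\section{Preliminaries}

Scalars are taken from the ring of integer polynomials in $\beta$, $a$ and $b$, with all the $1+\beta a_j$ inverted.

\subsection{The algebra $H$}

Fix a large integer $m$. Let $H$ be the algebra with generators $u_c$ for $|c|\le m$ and relations
\[
u_c^2=\beta u_c,\qquad u_cu_{c+1}u_c=u_{c+1}u_cu_{c+1},\qquad u_cu_{c'}=u_{c'}u_c\quad(|c-c'|\ge2).
\]
We set $u_c=0$ for $|c|>m$, so that the relations hold for all indices. The algebra has a basis $u_w$ indexed by permutations, and each product of generators is a power of $\beta$ times some $u_w$. The variables $x_r$ commute with $H$. As observed by Fomin and Kirillov \cite{FK}, the elements $h_c(z)=1+zu_c$ satisfy $h_c(y)h_c(z)=h_c(y\oplus z)$ and
\begin{equation}\label{ybe}
h_{c-1}(y)\,h_c(y\oplus z)\,h_{c-1}(z)=h_c(z)\,h_{c-1}(y\oplus z)\,h_c(y).
\end{equation}
Define polynomials $G_w(x|b)$ by
\[
A=\prod_{(r,c)}h_c(x_r\oplus b_{r+c})=\sum_w G_w(x|b)\,u_w,
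\]
where the pairs $(r,c)\in[n]\times\Z$ are taken in lexicographic order. For $b=0$ these are the stable Grothendieck polynomials of permutations, in $n$ variables.

We may instead order the pairs lexicographically by $(r+c,r)$. Indeed, two pairs whose relative order changes have $|c-c'|\ge2$. So if
\[
C_i=h_{i-1}(x_1\oplus b_i)\,h_{i-2}(x_2\oplus b_i)\cdots h_{i-n}(x_n\oplus b_i),\qquad A_i=\cdots C_{i-2}C_{i-1}C_i,
\]
then $A_i=1$ for $i\ll0$ and $A_i=A$ for $i\gg0$.

\subsection{Tableaux}

We use a skew version of a module from \cite{Bu}. Fix a partition $\kappa$, and let $V_\kappa$ have a basis $[\lambda]$ indexed by the partitions $\lambda\supset\kappa$. For $|c|\le m$, put $[\lambda]u_c=[\lambda\cup\alpha]$ if $\lambda$ has an addable box $\alpha$ of content $c$. Put $[\lambda]u_c=\beta[\lambda]$ if $\lambda$ has a removable box of content $c$ outside $\kappa$. Otherwise put $[\lambda]u_c=0$.

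For a set $I$ of pairs $(r,c)$, let $u_I$ be the product of the corresponding $u_c$ in either of the two orders above.

\begin{lemma}\label{module}
This makes $V_\kappa$ a right $H$-module, on which $u_cu_{c\pm1}u_c$ acts as zero. Suppose the contents of $\theta=\lambda/\kappa$ lie in $[-m,m]$. The coefficient of $[\lambda]$ in $[\kappa]u_I$ is $\beta^{|I|-|\theta|}$ if $I$ is the set of pairs $(r,c(\alpha))$ of a set-valued tableau of shape $\theta$, which is then unique, and is zero otherwise. In particular, the coefficient of $[\lambda]$ in $[\kappa]A$ is $G_\theta(x|b)$.
\end{lemma}

\begin{proof}
The quadratic and commutation relations are immediate. After a non-zero action of $u_c$, the diagram has a removable box of content $c$. Then $u_{c\pm1}$ can act non-trivially only by adding the box to its right or the box below it. After that, no box of content $c$ is addable or removable. So both sides of each braid relation act as zero.

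Let the factors of $u_I$ act in the lexicographic order of $(r,c)$, and write $r$ in the box which the factor $(r,c)$ adds or finds removable. The fillings which arise are those in which all entries of a cell precede all entries of its right and lower neighbours in this order. These neighbours have content larger by one and smaller by one respectively. So the condition is that rows increase weakly and columns strictly. Every entry of a cell except the first contributes a factor $\beta$.
\end{proof}

\subsection{Isobaric divided difference operators}

Let $s_r$ exchange $x_r$ and $x_{r+1}$, and put
\[
\pi_rf=\frac{(1+\beta x_{r+1})f-(1+\beta x_r)s_rf}{x_r-x_{r+1}}.
\]
These operators satisfy the braid relations. Write $\langle f\rangle=\pi_{w_0}f$, where $w_0$ is the longest element of $S_n$. The map $\langle\cdot\rangle$ is linear over symmetric polynomials. The operator $\pi_r$ is linear over $s_r$-invariant polynomials and its values are $s_r$-invariant, so $\pi_r((\pi_rf)g)=(\pi_rf)(\pi_rg)=\pi_r(f\,\pi_rg)$. Since $w_0$ has a reduced word ending in $s_r$,
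\begin{equation}\label{adjoint}
\langle(\pi_rf)\,g\rangle=\langle f\,\pi_rg\rangle.
\end{equation}

For a sequence $q=(q_1,\dots,q_n)$ of positive integers, let
\[
E_q=\prod_{r=1}^n\prod_{j=1}^{q_r-1}(x_r\oplus a_j).
\]
For a partition $\rho$ with at most $n$ parts, let $p(\rho)_r=\rho_r+n+1-r$. We use the known formula
\begin{equation}\label{alternant}
\langle E_{p(\rho)}\rangle=G_\rho(x|a).
\end{equation}
Here $E_{p(\rho)}$ is the double Grothendieck polynomial of a dominant permutation, $\pi_{w_0}$ takes it to that of a Grassmannian permutation, and the tableau formula for the latter is proved in \cite{KMY}. See also \cite[\S2]{IN}.

\section{A Recurrence for the Coefficients}

Our plan is to multiply $E_{p(\mu)}$ by the factors $C_i$ one at a time. The partial products $A_i$ are not symmetric, but the following lemma, a variant of an identity from \cite{FK}, is an adequate substitute.

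\begin{lemma}\label{exchange}
For $1\le r<n$ we have $\pi_rA_i=A_i(u_{i-r}-\beta)$. Moreover $A$ is symmetric in $x$.
\end{lemma}

\begin{proof}
Let $y=x_{r+1}\ominus x_r$. We show by induction on $i$ that $s_rA_i=A_ih_{i-r}(y)$, which is trivial for $i\ll0$. Put $c=i-r$ and $z=x_r\oplus b_i$, so that $x_{r+1}\oplus b_i=y\oplus z$. By induction, $s_rA_i=A_{i-1}h_{c-1}(y)\,s_rC_i$. The factor $h_{c-1}(y)$ commutes with the first $r-1$ factors of $s_rC_i$, and together with the next two it forms the left side of \eqref{ybe}. After applying \eqref{ybe}, the factor $h_c(y)$ commutes with all later factors. This gives $A_{i-1}C_ih_c(y)$, as claimed.

Substituting in the definition of $\pi_r$, and using $(1+\beta x_r)y=x_{r+1}-x_r$, gives the first assertion. Taking $i\gg0$ gives the second.
\end{proof}

Define $\Phi_i(q)=\langle A_iE_q\rangle$, and let $\ep_r$ be the $r$-th unit vector.

\begin{lemma}\label{straighten}
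If $q_r=q_{r+1}$, then $\Phi_i(q)=\Phi_i(q+\ep_r)(u_{i-r}-\beta)$.
\end{lemma}

\begin{proof}
The polynomial $E_q$ is $s_r$-invariant, $E_{q+\ep_r}=(x_r\oplus a_{q_r})E_q$, and $\pi_r(x_r\oplus a_{q_r})=1$. Hence $E_q=\pi_rE_{q+\ep_r}$. Now apply \eqref{adjoint} and Lemma \ref{exchange}.
\end{proof}

Let $\rho\subset\sigma$ be partitions with at most $n$ parts such that $\sigma/\rho$ is a vertical strip, possibly empty. For $i\in\Z$, put $z_r=b_i\ominus a_{p(\rho)_r}$ and define $W_i(\sigma/\rho)=f_1f_2\cdots f_n$, where
\begin{equation}\label{weights}
f_r=\begin{cases}
h_{i-r}(z_r)&\text{if the strip has no box in row $r$,}\\
h_{i-r-1}(z_r)\,u_{i-r}&\text{if it has boxes in rows $r$ and $r+1$ in the same column,}\\
(1+\beta z_r)\,u_{i-r}&\text{otherwise.}
\end{cases}
\end{equation}

\begin{proposition}\label{recurrence}
We have
\[
\Phi_i(p(\rho))=\sum_\sigma\Phi_{i-1}(p(\sigma))\,W_i(\sigma/\rho),
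\]
where the sum is over all $\sigma$ as above.
\end{proposition}

\begin{proof}
Write $p=p(\rho)$, and for $S\subset[n]$ let $\ep_S=\sum_{r\in S}\ep_r$. Put $g_r^S=h_{i-r}(z_r)$ if $r\notin S$, and $g_r^S=h_{i-r}(z_r)u_{i-r}=(1+\beta z_r)u_{i-r}$ if $r\in S$. Since $x_r\oplus b_i=z_r\oplus(x_r\oplus a_{p_r})$, we have
\[
h_{i-r}(x_r\oplus b_i)=h_{i-r}(z_r)\bigl(1+(x_r\oplus a_{p_r})u_{i-r}\bigr),
\]
and therefore
\begin{equation}\label{raw}
C_iE_p=\sum_{S\subset[n]}E_{p+\ep_S}\,g_1^S\cdots g_n^S.
\end{equation}

Call $r<n$ \emph{tight} if $\rho_r=\rho_{r+1}$. Put $f_r^S=h_{i-r-1}(z_r)u_{i-r}$ if $r$ is tight and $r,r+1\in S$, and put $f_r^S=g_r^S$ otherwise. The braid relation gives $h_{c-1}(z)u_cu_{c-1}=u_cu_{c-1}h_c(z)$. By descending induction on $r$ it follows that
\begin{equation}\label{divisible}
f_r^S\cdots f_n^S\in u_{i-r}H\qquad\text{whenever }r\in S.
\end{equation}

Let $\mathcal S_k$ consist of the sets $S$ such that, for all tight $r\ge k$, $r+1\in S$ implies $r\in S$. We claim that for each $k\in[n]$,
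\begin{equation}\label{interpolate}
\Phi_i(p)=\sum_{S\in\mathcal S_k}\Phi_{i-1}(p+\ep_S)\,g_1^S\cdots g_{k-1}^S\,f_k^S\cdots f_n^S.
\end{equation}
The case $k=n$ follows from \eqref{raw}. The case $k=1$ is the proposition, because $\mathcal S_1$ consists of the row sets of the vertical strips that can be added to $\rho$.

In passing from $k=r+1$ to $k=r$, the only terms affected are those with $r$ tight and $r+1\in S$. They come in pairs $S$ and $S'=S\cup\{r\}$, where $r\notin S$. The products $P=g_1^S\cdots g_{r-1}^S$ and $Q=f_{r+1}^S\cdots f_n^S$ are the same for $S$ and $S'$. Put $c=i-r$. The sequence $p+\ep_S$ has equal terms in positions $r$ and $r+1$, so Lemma \ref{straighten} gives
\[
\Phi_{i-1}(p+\ep_S)=\Phi_{i-1}(p+\ep_{S'})(u_{c-1}-\beta).
\]
As $u_{c-1}$ commutes with $P$, the sum of the two terms is $\Phi_{i-1}(p+\ep_{S'})\,PKQ$, where
\[
K=(u_{c-1}-\beta)(1+z_ru_c)+(1+\beta z_r)u_c=(u_{c-1}-\beta)+h_{c-1}(z_r)u_c.
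\]
By \eqref{divisible}, $(u_{c-1}-\beta)Q=0$. Thus $KQ=f_r^{S'}Q$, and the pair combines to give the term of \eqref{interpolate} with $k=r$ indexed by $S'$.
\end{proof}

\section{Calculation of the Coefficients}

\subsection{Solution for an arbitrary permutation}

A \emph{chain} from $\mu$ to $\nu$ is a sequence $(\rho^{(i)})_{i\in\Z}$ of partitions with at most $n$ parts such that $\rho^{(i)}=\mu$ for $i\gg0$, $\rho^{(i)}=\nu$ for $i\ll0$, and each $\rho^{(i-1)}/\rho^{(i)}$ is a vertical strip.

\begin{theorem}\label{hecke}
The coefficient of $G_\nu(x|a)$ in $G_w(x|b)\,G_\mu(x|a)$ is the coefficient of $u_w$ in
\begin{equation}\label{chains}
\sum\ \prod_iW_i\bigl(\rho^{(i-1)}/\rho^{(i)}\bigr),
\end{equation}
where the sum is over all chains from $\mu$ to $\nu$, and $i$ increases from left to right in the product.
\end{theorem}

\begin{proof}
For $i\gg0$ we have $\Phi_i(p(\mu))=A\,G_\mu(x|a)$, by \eqref{alternant} and the symmetry of $A$. For $i\ll0$ we have $\Phi_i(p(\nu))=G_\nu(x|a)$. Iterating Proposition \ref{recurrence} shows that \eqref{chains} is the coefficient of $G_\nu(x|a)$ in $A\,G_\mu(x|a)$.
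\end{proof}

No subtraction occurs in \eqref{weights}. Also each $b_i\ominus a_j$ occurs in at most one factor of a given product, since the numbers $p(\rho)_r$ are distinct. For $a=b=0$ and $\mu=\emptyset$, a chain is an increasing tableau, and we obtain a rule of the type found in \cite{BKSTY}.

\subsection{Solution for skew diagrams}

\begin{lemma}\label{order}
In a set-valued tableau, equal numbers are read in order of decreasing content. An entry $(r,\alpha)$ is read before an entry $(r+1,\alpha')$ if and only if $c(\alpha')<c(\alpha)$. Moreover $c(\alpha')=c(\alpha)-1$ if and only if $\alpha'$ is directly below $\alpha$.
\end{lemma}

\begin{proof}
Equal numbers form a horizontal strip, which gives the first assertion. If $\alpha'=\alpha$, then $r+1$ is read first. If $\alpha'\ne\alpha$ is weakly to the left of $\alpha$, it must be strictly lower. It is then read later and has smaller content, the difference being one only when it is directly below $\alpha$. If $\alpha'$ is strictly to the right of $\alpha$, it is read first. It is at most one row lower than $\alpha$, so its content is not smaller.
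\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\theta=\lambda/\kappa$. By Lemma \ref{module} and Theorem \ref{hecke}, $g_{\theta\mu}^\nu(a,b)$ is the coefficient of $[\lambda]$ when \eqref{chains} acts on $[\kappa]$. In the second case of \eqref{weights}, the product $f_{r+1}\cdots f_n$ lies in $u_{i-r-1}H$ by \eqref{divisible}. Since $u_{i-r-1}u_{i-r}u_{i-r-1}$ acts as zero on $V_\kappa$, we may replace $f_r$ by $u_{i-r}$ in this case.

Now expand the products. A term consists of a chain together with a set $I$ of pairs $(r,c)$, recording the factors from which $u_c$ is taken, where $c=i-r$. Bar the pair $(r,i-r)$ if $\rho^{(i-1)}/\rho^{(i)}$ has a box in row $r$. All such pairs belong to $I$, and they determine the chain. The term is $u_I$ times a scalar. An unbarred pair contributes $z_r$ to this scalar, and a barred pair contributes $1$ or $1+\beta z_r$ according as it falls under the second or third case of \eqref{weights}. By Lemma \ref{module}, only the sets $I$ coming from set-valued tableaux $T$ of shape $\theta$ matter, and each brings a factor $\beta^{|T|-|\theta|}$.

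It remains to compare the conditions on the bars. They define a chain from $\mu$ to $\nu$ exactly when, on reading them by decreasing $i=r+c$ and for fixed $i$ by increasing $r$, we pass from $\mu$ to $\nu$ through partitions. This depends only on the relative order of the barred $r$'s and $(r+1)$'s for each $r$. By Lemma \ref{order}, that order is the same as in column order. So the condition is that $T$ fits $(\mu,\nu)$. The same lemma shows that $z_r=z(r,\alpha)$, and that the second case of \eqref{weights} occurs precisely for the stacked entries.
\end{proof}

\begin{example}
Take $n=2$, $\theta=(1^2)$ and $\mu=\emptyset$, and write $z_j=b_1\ominus a_j$. There is one tableau. We may bar neither entry, the $1$ alone, or both, and in the last case the $1$ is stacked. Hence
\[
G_{(1^2)}(x|b)=z_1z_2+z_1(1+\beta z_2)\,G_{(1)}(x|a)+(1+\beta z_1)\,G_{(1^2)}(x|a).
\]
The last coefficient is the one for which the formula of \cite{Mc} fails; see Remark 6.6 there.
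\end{example}

\subsection{Specialisations}

If $a=b=0$, only fully barred tableaux contribute, each with weight $\beta^{|\nu|-|\mu|-|\theta|}$. This is the main theorem of \cite{Mc}. If $\theta$ has at most one box in each column, no entry is stacked, and we recover \cite[Theorem 6.1]{Mc}.

Allowing skew shapes also gives a rule for $b=a$ which is positive in the sense of \cite{AGM}. For a partition $\lambda$, let $\lambda^*$ be its rotation through $180^\circ$ about a point of the main diagonal, and let $a^*_i=a_{n+1-i}$. Rotating tableaux and replacing $r$ by $n+1-r$ shows, by symmetry in $x$, that $G_\lambda(x|a)=G_{\lambda^*}(x|a^*)$. The following argument is modelled on those of Molev \cite{Mo} and Kreiman \cite{Kr} for $\beta=0$.

\begin{corollary}
Compute $g_{\lambda\mu}^\nu(a,a)=g_{\lambda^*\mu}^\nu(a,a^*)$ by Theorem A. Then the weight of each tableau is a polynomial with non-negative integer coefficients in $\beta$ and the $a_i\ominus a_{i+1}$.
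\end{corollary}

\begin{proof}
Here $z(r,\alpha)=a_{n+1-r-c(\alpha)}\ominus a_{n+1-r+\rho_r}$. For $i<j$ we have $a_i\ominus a_j=(a_i\ominus a_{i+1})\oplus\dots\oplus(a_{j-1}\ominus a_j)$. So it suffices to show that $\rho_r\ge-c(\alpha)$ for all entries of a tableau of non-zero weight.

Number the columns of $\lambda^*$ from the right, and let $r_l$ be the last number read in column $l$. It lies in the bottom cell, which has content $1-l$. We show by induction that $\rho_{r_l}\ge l$ once column $l$ has been read. If $l>1$, each $r$ in column $l$ is at most $r_{l-1}$. Hence for every $l$, the entries of column $l$ satisfy $\rho_r\ge l-1\ge-c(\alpha)$. If $\rho_{r_l}=l-1$ when the last entry is reached, then $z$ vanishes at that entry, so it must be barred. This completes the induction.
\end{proof}

\section{Positivity via Hodge Modules}

We now work over $\C$. Let $\TT$ be a torus with character lattice $\Lambda$. Let it act linearly on $U=\C^N$, so that the coordinate functions $t_1,\dots,t_N$ have weights $\tau_1,\dots,\tau_N$ lying in an open half-space. Put $q_k=e^{\tau_k}$. We identify $K_\TT(U)$ with $\Z[\Lambda]$.

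\subsection{Mixed Hodge modules}

We use right $D$-modules on $U$, identified with their global sections. Call a filtered module $(M,F)$ \emph{Hodge} if, up to a shift of $F$, it is a direct summand of the filtered module underlying an algebraic mixed Hodge module.

Such a module has a Kashiwara--Malgrange filtration $V$ along $t_N=0$. This is increasing, exhaustive and discretely indexed by $\Q$. Each $V_\alpha M$ is stable under $t_N\partial_N$ and under $t_k,\partial_k$ for $k<N$, and $t_N\partial_N-\alpha$ is nilpotent on $\gr^V_\alpha M$. We need three facts from Saito's theory \cite[\S\S3.2, 5.1]{S1}, \cite[\S\S2--4]{S2}; see also \cite{Sc}. The first two pass to direct summands because $V$ is functorial.

\begin{enumerate}
\item[(H1)] The map $t_N:F_pV_\alpha M\to F_pV_{\alpha-1}M$ is bijective for $\alpha<0$. The map $\partial_N:F_{p-1}\gr^V_{\alpha-1}M\to F_p\gr^V_\alpha M$ is surjective for $\alpha>0$.
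\item[(H2)] For $-1\le\alpha\le0$, the module $(\gr^V_\alpha M,F)$ on the hyperplane $t_N=0$ is Hodge. (It is a summand of the nearby or vanishing cycles.)
\item[(H3)] Let $Z$ be smooth of dimension $l$, let $\pi:Z\to U$ be projective, and let $D\subset Z$ be a simple normal crossing divisor. Then $M=\mathcal H^0\pi_+\omega_Z(*D)$ is Hodge, with $F_{-l-1}M=0$ and $F_{-l}M=H^0(Z,\omega_Z(D))$. (This follows from strictness of the direct image.)
\end{enumerate}

Say that $M$ is \emph{graded} if $M=\bigoplus_{\lambda\in\Lambda\otimes\Q}M_\lambda$, where for each $\zeta\in\operatorname{Lie}\TT$ the operator
\begin{equation}\label{euler}
\lambda(\zeta)+\sum_k\tau_k(\zeta)\,t_k\partial_k
\end{equation}
is locally nilpotent on $M_\lambda$. Multiplication by $t_k$ then raises degrees by $\tau_k$. If the data in (H3) are $\TT$-equivariant, then $M$ is an equivariant $D$-module (see \cite[\S11.5]{HTT}). This means that \eqref{euler} vanishes on the weight space $M_\lambda$, so $M$ is graded by its $\TT$-weights.

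\begin{lemma}\label{character}
Let $(M,F)$ be Hodge and graded. Suppose that $F_{p-1}M=0$ and that $F_pM$ is a graded subspace. Then the character of $F_pM$ is a finite sum of series
\begin{equation}\label{cone}
\prod_{k\in L}\frac{q_k^{\alpha_k}}{1-q_k},\qquad L\subset[N],\quad\alpha_k\in\Q,\quad0<\alpha_k\le1.
\end{equation}
\end{lemma}

\begin{proof}
The character is defined because $F_pM$ is finitely generated over $\C[U]$. We use induction on $N$. For $N=0$, the space $M=M_0$ is finite-dimensional and the claim is clear.

Let $N>0$. Each $V_\alpha M$ is stable under the operators \eqref{euler}, so it is a graded subspace. By (H1), $F_p\gr^V_\alpha M=0$ for $\alpha>0$, and so $F_pM\subset V_0M$. Again by (H1), multiplication by $t_N$ is injective on $F_pV_{<0}M$ with image $F_pV_{<-1}M$. Therefore
\[
\ch F_pM=\ch F_p\gr^V_0M+\frac1{1-q_N}\sum_{-1\le\alpha<0}\ch F_p\gr^V_\alpha M,
\]
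and the sum is finite. Since $t_N\partial_N-\alpha$ is nilpotent on $\gr^V_\alpha M$, this module is graded as a module on the hyperplane once its degree $\lambda$ is renamed $\lambda+\alpha\tau_N$. By (H2) and induction, $\ch F_p\gr^V_\alpha M$ is $q_N^{-\alpha}$ times a finite sum of series \eqref{cone} with $L\subset[N-1]$. The lemma follows.
\end{proof}

\subsection{A positivity criterion}

We use the Kawamata--Viehweg theorem \cite[Theorem 1-2-3]{KMM} in the following form. Let $\pi$ be a projective morphism from a smooth variety $Z$. If a simple normal crossing divisor $D$ is the support of an effective $\pi$-nef and $\pi$-big divisor $D'$, then $R^i\pi_*\omega_Z(D)=0$ for $i>0$. (Note that $D=\lceil\epsilon D'\rceil$ for small $\epsilon>0$.)

\begin{proposition}\label{criterion}
Let $Z$ be a smooth irreducible $\TT$-variety, let $\pi:Z\to U$ be projective and equivariant, and let $D$ be a $\TT$-stable simple normal crossing divisor. Suppose that $D$ is the set-theoretic preimage of a hyperplane under a morphism $\varphi$ from $Z$ to a projective space, and that $(\pi,\varphi)$ is generically finite onto its image. Put $\Delta=N-\dim Z$. Then $(-1)^\Delta\pi_*[\OO_Z(-D)]$ is a finite sum of terms
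\begin{equation}\label{term}
\prod_{k\notin S}q_k^{\gamma_k}\prod_{k\in S}(q_k-1),
\end{equation}
in each of which $S\subset[N]$, $|S|\ge\Delta$, $0\le\gamma_k<1$ and $\sum_{k\notin S}\gamma_k\tau_k\in\Lambda$.
\end{proposition}

\begin{proof}
The pull-back of the hyperplane is $\pi$-nef and $\pi$-big, so $\omega_Z(D)$ has no higher direct images. Let $c=\pi_*[\OO_Z(-D)]$, and let $c^\vee$ be obtained from $c$ by inverting all characters. Grothendieck duality gives
\begin{equation}\label{duality}
\ch H^0(Z,\omega_Z(D))=(-1)^\Delta c^\vee\prod_{k=1}^N\frac{q_k}{1-q_k}.
\end{equation}
By (H3) and Lemma \ref{character}, the left side is a finite sum of series \eqref{cone}.

These series have non-negative coefficients, so there is no cancellation. In particular, $\sum_{k\in L}\alpha_k\tau_k\in\Lambda$ for each of them. Next, restrict to a one-parameter subgroup on which all $\tau_k$ are positive. The left side of \eqref{duality} becomes the Hilbert series of a module supported on $\pi(Z)$, so its pole at $1$ has order at most $\dim Z$. Hence $|L|\le\dim Z$ for each series. Solving \eqref{duality} for $c$ turns \eqref{cone} into \eqref{term}, with $S=[N]\setminus L$ and $\gamma_k=1-\alpha_k$.
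\end{proof}

\section{Double Grothendieck Polynomials and Quantum $K$-theory}\label{flags}

\subsection{The coefficients as Euler characteristics}

Let $G$ be a connected reductive group, with opposite Borel subgroups $B$ and $B^-$ meeting in a maximal torus $\TT$. The roots of $B$ are the positive ones. Let $X=G/P$ with $P\supset B$. For minimal coset representatives $v$ and $w$, let $X^v$ be the $B^-$-stable Schubert variety of codimension $\ell(v)$ and $X_w$ the $B$-stable one of dimension $\ell(w)$. The classes $\OO^v=[\OO_{X^v}]$ and $\xi_w=[\OO_{X_w}(-\partial X_w)]$ are dual bases of $K_\TT(X)$ under the Euler characteristic pairing \cite{GK}. The quantum product is written
\[
\OO^u\star\OO^v=\sum_{w,d}N_{uv}^{w,d}\,Q^d\OO^w,
\]
where $d$ runs over effective curve classes. We put $\deg d=\int_dc_1(T_X)$.

Let $\MM$ be the stack of three-pointed stable maps to $X$ of genus zero and degree $d$. It is smooth and proper of dimension $\dim X+\deg d$, its boundary has normal crossings, and its coarse space is projective \cite{FP}. Let $\mathcal D$ be the reduced divisor where some node separates the third marked point from the other two. For $\phi\in K_\TT(X)$, the coefficient of $Q^d\OO^w$ in $\phi\star\OO^v$ is
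\begin{equation}\label{givental}
\chi\bigl(\MM,\ \ev_1^*\phi\cdot\ev_2^*\OO^v\cdot\ev_3^*\xi_w\cdot[\OO(-\mathcal D)]\bigr).
\end{equation}
This formula is implicit in \cite{Gi2} and is stated in \cite[\S5]{BM}. It expresses the fact that inclusion--exclusion over the strata of $\mathcal D$ inverts the quantum metric. For $d=0$ we have $\MM=X$ and $\mathcal D=\emptyset$, and \eqref{givental} is a coefficient of the ordinary product.

\begin{proposition}\label{model}
Fix $v$, $w$ and $d$. There exist a smooth projective $\TT$-variety $Y$, possibly empty or disconnected, of pure dimension $\ell(w)-\ell(v)+\deg d$, an equivariant map $f:Y\to X$, and a $\TT$-stable simple normal crossing divisor $D\subset Y$, with the following properties.
\begin{enumerate}
\item For all $\phi$, \eqref{givental} is equal to $\chi(Y,f^*\phi\cdot[\OO_Y(-D)])$.
\item The divisor $D$ is the preimage of a hyperplane under a morphism $\varphi$ from $Y$ to a projective space, and $\varphi$ is generically finite on each component.
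\end{enumerate}
\end{proposition}

\begin{proof}
Take Bott--Samelson resolutions $\tilde X^v\to X^v$ and $\tilde X_w\to X_w$, equivariant for $B^-$ and $B$ respectively. The preimage $\partial$ of $\partial X_w$ has simple normal crossings, and the classes $[\OO_{\tilde X^v}]$ and $[\OO_{\tilde X_w}(-\partial)]$ push forward to $\OO^v$ and $\xi_w$; see \cite{Br,AGM}. Using $\ev_2$ and $\ev_3$, form
\[
\mathcal Y=\tilde X^v\times_X\MM\times_X\tilde X_w.
\]
As $\ev_3$ is $G$-equivariant, $\MM\times_X\tilde X_w$ is a fibre bundle over $\tilde X_w$. It is smooth, and $B$ acts on it, preserving the strata defined by the boundary of $\MM$ and by $\partial$. Kleiman's transversality theorem applies to a general translate of its map $\ev_2$ to $X$. Since $B^-B$ is open in $G$, no translation is needed.

Consequently $\mathcal Y$ is smooth of the stated dimension, and the pull-back $\mathcal E$ of $\mathcal D+\partial$ is a reduced normal crossing divisor. Moreover, at a general point of each component of $\mathcal Y$, the curve is irreducible and both resolutions are isomorphisms. By base change and the projection formula, \eqref{givental} equals $\chi(\mathcal Y,\ev_1^*\phi\cdot[\OO(-\mathcal E)])$.

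Next we construct $\varphi$. Embed $X$ in $\PP(V)$ for an irreducible representation $V$, and let $\delta$ be the degree of $d$ in this embedding. The extremal weight coordinate $p_w\in V^*$ vanishes on $X_w$ exactly along $\partial X_w$. The domain of a point of $\MM$ has a unique component onto which the three marked points retract to distinct points. Identify this component with $\PP^1$ by sending these points to $1$, $\infty$ and $0$, in that order. Represent the map on it by a $V$-valued binary form without base points. For each tree attached to the component, multiply by the linear form vanishing at the point of attachment, raised to the degree of the tree. The result is a form $\psi$ of degree $\delta$, defined up to a scalar. By Givental's lemma \cite{Gi1}, \cite[Lemma 2.6]{LLY}, this construction is a morphism
\[
\varphi:\MM\longrightarrow\PP\bigl(V\otimes H^0(\PP^1,\OO(\delta))\bigr).
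\]
It is injective on the locus of irreducible curves, so it is generically finite on each component of $\mathcal Y$.

Consider the hyperplane $p_w(\psi(0))=0$. A tree attached at $0$ carries the third marked point and no other, so it has positive degree by stability. Thus $\psi(0)=0$ exactly on $\mathcal D$. Away from $\mathcal D$, the vector $\psi(0)$ represents $\ev_3$. So the preimage of this hyperplane in $\mathcal Y$ is $\mathcal E$.

It remains to replace $\mathcal Y$ by a variety, which is unnecessary if $d=0$. The maps $\ev_1$ and $\varphi$ factor through the coarse space $\bar Y$. Let $\rho:Y\to\bar Y$ be an equivariant projective resolution such that the reduced preimage $D$ of the image of $\mathcal E$ has simple normal crossings. Let $f$ be the map induced by $\ev_1$. Then (2) holds.

For (1), we show that $R\rho_*\OO_Y(-D)$ is the direct image of $\OO(-\mathcal E)$ on $\bar Y$. \'Etale locally, $\bar Y=Y'/\Gamma$, where $Y'$ is smooth, $\mathcal E$ corresponds to a normal crossing divisor $E'$, and the finite group $\Gamma$ acts generically freely. Now suppose $(Y_1,D_1)\to(Y_2,D_2)$ is a proper generically finite surjection of normal crossing pairs, with $D_1$ the reduced preimage of $D_2$. Then a rational top form is a section of $\omega_{Y_2}(D_2)$ if and only if its pull-back is a section of $\omega_{Y_1}(D_1)$. Applying this to a pair dominating both $Y$ and $Y'$ gives $\rho_*\omega_Y(D)=\omega_{Y'}(E')^\Gamma$. The higher direct images vanish by the Kawamata--Viehweg theorem. Duality now gives $R\rho_*\OO_Y(-D)=\OO_{Y'}(-E')^\Gamma$, as required.
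\end{proof}

\subsection{Independent alphabets}

Set $\beta=-1$. Let $E$ and $E'$ be two copies of $\C^m$, and let $X$ be the variety of complete flags $F_\bullet$ in $E$. Enlarge $\TT$ to the product of the two diagonal tori, the second acting trivially on $X$. Name its characters on the basis vectors of $E$ and $E'$ as $(1-a_j)^{-1}$ and $(1-b_i)^{-1}$ respectively, and put $x_r=1-[F_r/F_{r-1}]$. Then $\GG_v(x;a)=\OO^v$ for $v\in S_m$.

For $u\in S_m$, the polynomial $\GG_u(x;b)$ is the equivariant $K$-class of the matrix Schubert variety $M_u\subset\Hom(\C^m,E')$ \cite[Theorem A]{KM}. This variety has codimension $\ell(u)$ and is stable under the action of $B$ on $\C^m$. It has rational singularities, being locally a Schubert variety up to a smooth factor \cite{Fu}.

\begin{theorem}\label{triple}
Let $u,v,w\in S_m$, regard $\GG_u(x;b)$ as a class in $K_\TT(X)$, and put $\Delta=\ell(u)+\ell(v)-\ell(w)-\deg d$. The coefficient of $Q^d\OO^w$ in $\GG_u(x;b)\star\OO^v$ has the form
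\[
\sum_{\substack{S\subset[m]\times[m]\\|S|\ge\Delta}}n_S\,(-1)^{|S|-\Delta}\prod_{(i,j)\in S}(b_i\ominus a_j),
\]
where the $n_S$ are non-negative integers.
\end{theorem}

\begin{proof}
Let $U=\Hom(E,E')$. Its coordinate functions have characters
\[
q_{ij}=\frac{1-b_i}{1-a_j}=1-(b_i\ominus a_j),
\]
whose weights lie in an open half-space. Take $Y$, $f$, $D$ and $\varphi$ from Proposition \ref{model}. We may treat each component of $Y$ separately.

Let $\mathcal P\to Y$ be the principal $B$-bundle of isomorphisms $\C^m\to E$ which carry the standard flag to $f(y)$. Choose a projective resolution $\tilde M_u\to M_u$, equivariant for $B$ and for the torus of $E'$. Consider the map
\[
Z=\mathcal P\times^B\tilde M_u\longrightarrow\mathcal P\times^B\Hom(\C^m,E')=Y\times U.
\]
It is projective and birational onto its image, and it pushes $[\OO_Z]$ forward to $f^*\GG_u(x;b)$. Also $Z$ is smooth over $Y$, and $\dim U-\dim Z=\ell(u)-\dim Y=\Delta$. So Proposition \ref{criterion} applies to the projection $\pi:Z\to U$ and the pull-backs of $D$ and $\varphi$. By Proposition \ref{model}(1), $(-1)^\Delta$ times our coefficient is a sum of terms \eqref{term}.

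In such a term, regard $(\gamma_{ij})$ as a matrix vanishing on $S$. Its entries lie in $[0,1]$. The condition $\sum\gamma_{ij}\tau_{ij}\in\Lambda$ says that its row and column sums are integers. By the integrality theorem for network flows, there is a matrix of zeros and ones, also vanishing on $S$, with the same row and column sums. The monomial $\prod q_{ij}^{\gamma_{ij}}$ depends only on these sums. It is therefore a product of distinct $q_{ij}$ with $(i,j)\notin S$. Writing each of these as $1+(q_{ij}-1)$ expresses the term as a sum of products $\prod_{(i,j)\in S'}(q_{ij}-1)$ with $S'\supset S$. Finally, $q_{ij}-1=-(b_i\ominus a_j)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Choose $m$ so that $S_m$ contains $w$ and all permutations occurring in \eqref{defc}. Mapping \eqref{defc} to $K_\TT(X)$ shows that the case $\beta=-1$ is Theorem \ref{triple} with $d=0$. Give $\beta$ degree $-1$ and all other variables degree $1$. Then both sides of the formula in Theorem B are homogeneous of degree $\Delta$, so the formula holds for all $\beta$.
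\end{proof}

\begin{remark}
Maeno, Naito and Sagaki \cite[Theorem 2]{MNS} proved that the quantum double Grothendieck polynomial of \cite{LM}, with index $v$ and alphabet $a$, represents $\OO^v$. The quantisation map is linear over the coefficient ring, so the polynomial with index $u$ and alphabet $b$ represents the class $\GG_u(x;b)$ above. For large $m$, the coefficients in Theorem \ref{triple} are thus the structure constants of these polynomials with independent alphabets. Restoring $\beta$ by homogeneity gives \cite[Conjecture 3.23]{Sa}.
\end{remark}

\subsection{Equal alphabets}

\begin{proof}[Proof of Theorem C]
We may take $G$ adjoint, so that $\Lambda$ is the root lattice. Let $U$ be the unipotent radical of $B$, on which $\TT$ acts by conjugation. Identify $U$ with its Lie algebra, so that the $\tau_k$ are the negative roots. Take $Y$, $f$, $D$ and $\varphi$ from Proposition \ref{model}, let $\eta:\tilde X^u\to X$ be a Bott--Samelson resolution of $X^u$, and put
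\[
Z=\{(g,y,x)\in U\times Y\times\tilde X^u: g\,f(y)=\eta(x)\}.
\]
The map $U\times\tilde X^u\to X$ given by $(g,x)\mapsto g^{-1}\eta(x)$ is the restriction to an open set of the homogeneous fibre bundle $G\times^{B^-}\tilde X^u\to X$. So it is smooth of relative dimension $\dim U-\ell(u)$, and in each of its fibres the points with $x$ in the open cell are dense. The map $Z\to Y$ is a base change of this map and has the same two properties. It follows that $D$ pulls back to a simple normal crossing divisor on $Z$, and that $Z\to U\times Y$ is generically injective on each component.

As $Z$ is smooth of the expected dimension, the image of $[\OO_Z]$ in $K_\TT(U\times Y)$ is the pull-back of $\OO^u$ under $(g,y)\mapsto g\,f(y)$. Restricting to $g=1$ identifies this class with $f^*\OO^u$. Hence $\pi_*[\OO_Z(-D)]=N_{uv}^{w,d}$, where $\pi$ is the projection to $U$.

Now apply Proposition \ref{criterion} to each component of $Z$, with $\Delta=\ell(u)+\ell(v)-\ell(w)-\deg d$. In a term \eqref{term}, the exponent $\sum\gamma_k\tau_k$ lies in the root lattice and is a non-negative combination of negative roots. So $\prod q_k^{\gamma_k}$, like each $q_k$, is a monomial in the $e^{-\alpha_i}$ with non-negative integer exponents. Such a monomial is $1$ plus a polynomial with non-negative integer coefficients in the $e^{-\alpha_i}-1$. The theorem follows.
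\end{proof}

\begin{thebibliography}{BCMP2}
\small

\bibitem[AGM]{AGM} D. Anderson, S. Griffeth and E. Miller, \emph{Positivity and Kleiman transversality in equivariant $K$-theory of homogeneous spaces}, J. Eur. Math. Soc. \textbf{13} (2011), 57--84.

\bibitem[Br]{Br} M. Brion, \emph{Positivity in the Grothendieck group of complex flag varieties}, J. Algebra \textbf{258} (2002), 137--159.

\bibitem[Bu]{Bu} A. S. Buch, \emph{A Littlewood--Richardson rule for the $K$-theory of Grassmannians}, Acta Math. \textbf{189} (2002), 37--78.

\bibitem[BCMP1]{BCMP1} A. S. Buch, P.-E. Chaput, L. C. Mihalcea and N. Perrin, \emph{A Chevalley formula for the equivariant quantum $K$-theory of cominuscule varieties}, Algebr. Geom. \textbf{5} (2018), 568--595.

\bibitem[BCMP2]{BCMP2} A. S. Buch, P.-E. Chaput, L. C. Mihalcea and N. Perrin, \emph{Positivity of minuscule quantum $K$-theory}, arXiv:2205.08630.

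\bibitem[BKSTY]{BKSTY} A. S. Buch, A. Kresch, M. Shimozono, H. Tamvakis and A. Yong, \emph{Stable Grothendieck polynomials and $K$-theoretic factor sequences}, Math. Ann. \textbf{340} (2008), 359--382.

\bibitem[BM]{BM} A. S. Buch and L. C. Mihalcea, \emph{Quantum $K$-theory of Grassmannians}, Duke Math. J. \textbf{156} (2011), 501--538.

\bibitem[FGX]{FGX} N. J. Y. Fan, P. L. Guo and R. Xiong, \emph{Bumpless pipe dreams meet puzzles}, arXiv:2309.00467.

\bibitem[FK]{FK} S. Fomin and A. N. Kirillov, \emph{Grothendieck polynomials and the Yang--Baxter equation}, Proc. Formal Power Series and Algebraic Combinatorics (1994), 183--190.

\bibitem[Fu]{Fu} W. Fulton, \emph{Flags, Schubert polynomials, degeneracy loci, and determinantal formulas}, Duke Math. J. \textbf{65} (1992), 381--420.

\bibitem[FP]{FP} W. Fulton and R. Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), 45--96.

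\bibitem[GX]{GX} Y. Gao and R. Xiong, \emph{Graham positivity of triple Schubert calculus}, arXiv:2506.09421.

\bibitem[Gi1]{Gi1} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996), 613--663.

\bibitem[Gi2]{Gi2} A. Givental, \emph{On the WDVV equation in quantum $K$-theory}, Michigan Math. J. \textbf{48} (2000), 295--304.

\bibitem[GK]{GK} W. Graham and S. Kumar, \emph{On positivity in $T$-equivariant $K$-theory of flag varieties}, Int. Math. Res. Not. (2008), rnn093.

\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, Boston, 2008.

\bibitem[IN]{IN} T. Ikeda and H. Naruse, \emph{$K$-theoretic analogues of factorial Schur $P$- and $Q$-functions}, Adv. Math. \textbf{243} (2013), 22--66.

\bibitem[KMM]{KMM} Y. Kawamata, K. Matsuda and K. Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. \textbf{10} (1987), 283--360.

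\bibitem[KM]{KM} A. Knutson and E. Miller, \emph{Gr\"obner geometry of Schubert polynomials}, Ann. of Math. \textbf{161} (2005), 1245--1318.

\bibitem[KMY]{KMY} A. Knutson, E. Miller and A. Yong, \emph{Gr\"obner geometry of vertex decompositions and of flagged tableaux}, J. Reine Angew. Math. \textbf{630} (2009), 1--31.

\bibitem[Kr]{Kr} V. Kreiman, \emph{Equivariant Littlewood--Richardson skew tableaux}, arXiv:0706.3738.

\bibitem[LM]{LM} C. Lenart and T. Maeno, \emph{Quantum Grothendieck polynomials}, arXiv:math/0608232.

\bibitem[LLY]{LLY} B. H. Lian, K. Liu and S.-T. Yau, \emph{Mirror principle I}, Asian J. Math. \textbf{1} (1997), 729--763.

\bibitem[MNS]{MNS} T. Maeno, S. Naito and D. Sagaki, \emph{A presentation of the torus-equivariant quantum $K$-theory ring of flag manifolds of type $A$, Part II}, arXiv:2305.17685.

\bibitem[Mc]{Mc} P. J. McNamara, \emph{Factorial Grothendieck polynomials}, Electron. J. Combin. \textbf{13} (2006), \#R71.

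\bibitem[Mo]{Mo} A. I. Molev, \emph{Littlewood--Richardson polynomials}, J. Algebra \textbf{321} (2009), 3450--3468.

\bibitem[MS]{MS} A. I. Molev and B. E. Sagan, \emph{A Littlewood--Richardson rule for factorial Schur functions}, Trans. Amer. Math. Soc. \textbf{351} (1999), 4429--4443.

\bibitem[PY]{PY} O. Pechenik and A. Yong, \emph{Equivariant $K$-theory of Grassmannians}, Forum Math. Pi \textbf{5} (2017), e3.

\bibitem[S1]{S1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 849--995.

\bibitem[S2]{S2} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 221--333.

\bibitem[Sa]{Sa} M. J. Samuel, \emph{Triple quantum $K$-theoretic Schubert calculus}, arXiv:2612.01878.

\bibitem[Sc]{Sc} C. Schnell, \emph{An overview of Morihiko Saito's theory of mixed Hodge modules}, arXiv:1405.3096.

\bibitem[TY]{TY} H. Thomas and A. Yong, \emph{Equivariant Schubert calculus and jeu de taquin}, arXiv:1207.3209.

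\bibitem[WZ]{WZ} M. Wheeler and P. Zinn-Justin, \emph{Littlewood--Richardson coefficients for Grothendieck polynomials from integrability}, J. Reine Angew. Math. \textbf{757} (2019), 159--195.

\end{thebibliography}

\end{document}
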